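# On the Algebraic $K$-Theory of Monochromatic Layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the relative algebraic $K$-theory of a $T(h-1)$-equivalence of ring spectra agrees $T(h)$-locally with the suspended circle homotopy orbits of its relative topological Hochschild homology. This holds at all primes and all heights $h\geq 1$. For $h\ge 2$ and $E_n$-ring spectra it comes from a pullback square of $E_{n-1}$-ring spectra. The proof rests on a rigidity property of the Frobenius on $T(h)$-local periodic homology. For $h\geq 2$ this property also yields a closed formula for the $T(h)$-local $K$-theory of the $T(h-1)$-local sphere.

&nbsp;

In 1984 Waldhausen proposed to study the algebraic $K$-theory of the sphere spectrum through its chromatic localizations [Wa]. In the form described by Rognes [Ro2, §8], one considers the tower
$$K(\mathbb S)\to\cdots\to K(L_h^f\mathbb S)\to K(L^f_{h-1}\mathbb S)\to\cdots .$$
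Its $h$-th layer is the $K$-theory of the category $\mathcal M_h$ of compact $T(h)$-local spectra. By the purity theorem [LMMT], [CMNN], this layer contributes at only two positive heights, $h$ and $h+1$. The redshift theorems [Yu], [BSY], [Zh] prove non-vanishing at the top height, but do not identify the resulting spectra.

The main tool for such identifications is the trace to topological Hochschild homology. Brun, Fiedorowicz and Vogt were partly motivated by this connection when they proved that $THH$ of an $E_n$-ring spectrum is an $E_{n-1}$-ring spectrum [BFV]. We ask how much of $K(R)$ at a fixed height, together with its products, is determined by $THH(R)$ at the *same* height.

There are answers at heights $0$ and $1$. Goodwillie identified the rational relative $K$-theory of a nilpotent extension with shifted cyclic homology [Go]. A $p$-adic version is due to Beilinson [Be], and was turned into a pullback square by Antieau, Mathew, Morrow and Nikolaus [AMMN]. Devalapurkar and Raksit obtained $K(1)$-local analogues at odd primes from their description of $THH(\mathbb Z)$ in terms of the image of $J$ [DR].

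We give an answer at every height. Fix a prime $p$ and an integer $h\ge1$. Write $L=L_{T(h)}$, put $T(0)=\mathbb S[1/p]$, and let $\mathbb T$ be the circle group.

**Theorem A:** Let $f:R\to R'$ be a $T(h-1)$-equivalence of ring spectra. Then the fibers $K(f)$ and $THH(f)$ of the induced maps are related by a natural equivalence
$$L\,K(f)\simeq L\,\Sigma\, THH(f)_{h\mathbb T}.$$

No connectivity, commutativity or finiteness is assumed. Theorem A follows from a more precise statement.

**Theorem B:** For every small stable $\infty$-category $\mathcal C$ there is a natural pullback square
$$\begin{array}{ccc}
L\,K(\mathcal C)&\xrightarrow{\ \mathrm{tr}\ }&\big(L\,THH(\mathcal C)\big)^{h\mathbb T}\\
\downarrow&&\downarrow{\scriptstyle\mathrm{can}}\\
L\,K(L^f_{h-1}\mathcal C)&\longrightarrow&L\Big(\big(L\,THH(\mathcal C)\big)^{t\mathbb T}\Big).
\end{array}$$
For $h\geq2$ the square is lax symmetric monoidal in $\mathcal C$, so for an $E_n$-ring spectrum it is a pullback of $E_{n-1}$-ring spectra. For $h=1$ the same holds for connective ring spectra.

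In particular, $L_{T(h)}K(\mathcal M_h)\simeq L_{T(h)}\Sigma\,\mathbb{CP}^\infty_+$. Our method also computes the other half of Waldhausen's layers, where redshift takes place.

**Theorem C:** Let $h\geq2$ and $q=p^h$.

1. The $E_\infty$-ring spectrum $L\big((L\mathbb S)^{t\mathbb T}\big)$ has an endomorphism $\Phi$ extending the map of $(L\mathbb S)^{B\mathbb T}$ induced by the $p$-th power map of $\mathbb T$. There is an equivalence of $E_\infty$-ring spectra
$$L_{T(h)}K(L_{T(h-1)}\mathbb S)\simeq L\big((L\mathbb S)^{t\mathbb T}\big)^{\Phi=1}.$$
2. Let $E$ be the Lubin–Tate spectrum of the height $h$ Honda formal group over $\mathbb F_q$, with maximal ideal $\mathfrak m\subset E_0$. The completed $E$-homology groups of $K(L_{T(h-1)}\mathbb S)$ in degrees $0$ and $-1$ are the kernel and the cokernel of
$$E_0((t))^\wedge_{\mathfrak m}\longrightarrow E_0((t))^\wedge_{\mathfrak m},\qquad g(t)\longmapsto g([p](t))-g(t).$$
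The kernel is $E_0$. The cokernel is the completed free module on $1$ and the $t^{-i}$ with $i>0$, $q\nmid i$.

Modulo $\mathfrak m$, this is the Artin–Schreier complex computing the Galois cohomology of the local field $\mathbb F_q((t))$. Thus Theorem C is an analogue at higher heights of the Fontaine–Herr description of the Galois cohomology of $\mathbb Q_p$ [He]. For $h=2$ the spectrum in question was studied through topological cyclic homology by Levy [Le], and it appears in the disproof of the telescope conjecture [BHLS].

The case $h=1$ of Theorems A and B should be attributed, at odd primes, to [DR]. To our knowledge the cases $h\geq 2$ are new. We make no claim about the $T(h+1)$-local $K$-theory of an arbitrary monochromatic category of height $h$.

The argument uses no calculation of $THH$ beyond $THH(\mathbb S)=\mathbb S$. After smashing with the connective cover of $L^f_h\mathbb S$, the cyclotomic Frobenius becomes an endomorphism of $T(h)$-local periodic homology. The key result, Theorem 2.5, says that its fixed points do not change when the height $h$ part of the ring is removed.

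Three earlier ideas enter. Taking Frobenius fixed points after a localization follows the étale comparison theorem of Bhatt and Scholze [BS]. Tate constructions are used as rings of lower height in [Yu] and [DR]. Proving rigidity by factoring the Frobenius is known in crystalline cohomology as Dwork's trick.

We work with $\infty$-categories and write $\otimes$ for the smash product. Ring spectrum means $E_1$-ring spectrum, and $K$ is nonconnective $K$-theory. Stable categories are small and are replaced by their idempotent completions. We write $\mathcal C\otimes A$ for $\mathcal C\otimes\mathrm{Perf}(A)$.

## 1 Localizations and $K$-theory

This section fixes notation and lists the facts about $K$-theory that we use.

**1.1** For $i\geq1$ let $T(i)$ be the telescope of a $v_i$-self map of a finite $p$-local spectrum of type $i$. As in [LMMT], let $L^f_i$ be localization at $T(0)\oplus\dots\oplus T(i)$. It is a smashing localization. We abbreviate
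$$\lambda=L^f_{h-1},\qquad \lambda\mathcal C=\mathcal C\otimes\lambda\mathbb S .$$
The following facts are standard.

* Bounded above spectra are $T(i)$-acyclic for $i\ge 1$.
* $p$-adic equivalences are $T(h)$-equivalences.
* $\lambda$-local spectra are $T(h)$-acyclic, and they are closed under limits and colimits.
* The fiber of $L^f_hX\to LX$ is $\lambda$-local.

**1.2 Definition:** Let $j$ be the $E_\infty$-ring spectrum $\tau_{\geq0}L^f_h\mathbb S$. Its unit $\mathbb S\to j$ is a $T(h)$-equivalence.

**1.3 Lemma:** Give all spectra the trivial action. Then $j^{tC_p}$ is $T(h)$-acyclic, and the maps $j^{t\mathbb T}\to(L\mathbb S)^{t\mathbb T}$ and $(\tau_{\geq0}E)^{t\mathbb T}\to E^{t\mathbb T}$ are $T(h)$-equivalences. So are the corresponding maps of homotopy fixed points.

**Proof:** Let $G$ be $C_p$ or $\mathbb T$, and let $Z$ be either bounded above or $\lambda$-local. Then $Z^{hG}$ has the same property, so it is $T(h)$-acyclic. The spectrum $Z_{hG}$ is a colimit of $T(h)$-acyclic spectra. Hence $Z^{tG}$ is $T(h)$-acyclic too.

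The fibers of $j\to L\mathbb S$ and $\tau_{\geq0}E\to E$ are extensions of such spectra. So these maps induce $T(h)$-equivalences on $(-)^{hG}$ and $(-)^{tG}$. Finally, Kuhn proved that $Z^{tC_p}$ is $T(h)$-acyclic whenever $Z$ is $T(h)$-local [Ku]. Apply this to $L\mathbb S$. $\Box$

**1.4** We use three theorems.

* **Purity** [LMMT], [CMNN]. A $T(h-1)\oplus T(h)$-equivalence of ring spectra induces a $T(h)$-equivalence on $K$-theory.
* **Dundas–Goodwillie–McCarthy** [DGM]. If a map of connective ring spectra is an isomorphism on $\pi_0$, the trace from its relative $K$-theory to its relative $TC$ is a $p$-adic equivalence.
* **Mitchell** [Mi]. For $h\geq 2$ the ring spectrum $K(\mathbb Z)$ is $K(h)$-acyclic, and hence $T(h)$-acyclic.

Every stable category is the filtered union of the thick subcategories generated by finitely many objects, and these have the form $\mathrm{Perf}(R)$. Since $K$ preserves filtered colimits, we can apply purity to categories.

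**1.5** The category $\mathcal M_h$ is the thick subcategory of $\mathrm{Perf}(L^f_h\mathbb S)$ generated by $T(h)$. The sequence
$$\mathcal C\otimes\mathcal M_h\to\mathcal C\otimes L^f_h\mathbb S\to\lambda\mathcal C$$
is exact. By localization and purity it gives a natural fiber sequence
$$LK(\mathcal C\otimes\mathcal M_h)\to LK(\mathcal C)\to LK(\lambda\mathcal C).$$

Trace methods require connective replacements of $\lambda\mathbb S$. It is essential for us that the replacement is allowed to vary.

**1.6 Definition:** A connective $E_\infty$-ring spectrum $A$ is *admissible* if $\pi_0A=\mathbb Z$, the unit $\mathbb S\to A$ is a $\lambda$-equivalence, and $A$ is $T(h)$-acyclic.

**1.7** Let $D$ be any $T(h)$-acyclic $E_\infty$-ring spectrum whose unit is a $\lambda$-equivalence. Put
$$D^\flat=\tau_{\geq0}D\times_{\pi_0D}\mathbb Z .$$
Since $D[1/p]\simeq\mathbb S[1/p]$, the cofiber of $D^\flat\to D$ is bounded above and has $p$-power torsion homotopy groups. So it is $T(i)$-acyclic for all $i\geq0$, and $D^\flat$ is admissible. In particular, $A_0=(\lambda\mathbb S)^\flat$ is admissible.

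## 2 The Frobenius on periodic homology

**2.1** We use cyclotomic spectra in the sense of Nikolaus and Scholze [NS]. Only the $\mathbb T$-action and the Frobenius $\varphi:Y\to Y^{tC_p}$ at $p$ play a role. We identify $\mathbb T/C_p$ with $\mathbb T$. There is a fiber sequence
$$\Sigma Y_{h\mathbb T}\to Y^{h\mathbb T}\xrightarrow{\ \mathrm{can}\ }Y^{t\mathbb T}.$$
There is also a natural map $\gamma:Y^{t\mathbb T}\to(Y^{tC_p})^{h\mathbb T}$, which is a $p$-adic equivalence if $Y$ is bounded below [NS, II.4.2]. For such $Y$, up to $p$-completion, $TC(Y)$ is the equalizer of
$$\varphi^{h\mathbb T},\ \gamma\circ\mathrm{can}:\ Y^{h\mathbb T}\rightrightarrows(Y^{tC_p})^{h\mathbb T}.$$

All these functors and maps are lax symmetric monoidal, and so is the trace $K\to TC$ [BGT]. The functor $THH$ is symmetric monoidal. The Frobenius of $X\otimes Y$ is the composite
$$X\otimes Y\xrightarrow{\ \varphi\otimes\varphi\ }X^{tC_p}\otimes Y^{tC_p}\xrightarrow{\ \mu\ }(X\otimes Y)^{tC_p}.$$

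A spectrum $Z$ defines a cyclotomic spectrum $Z^{\mathrm{triv}}$ with trivial action and Frobenius $Z\to Z^{hC_p}\to Z^{tC_p}$. We put $J=j^{\mathrm{triv}}$.

**2.2** By [CMM, §2], the functor $TC/p$ preserves colimits of connective cyclotomic spectra. Connective spectra are generated by $\mathbb S$ under colimits. Hence, for connective $Y$ and $Z$, the map
$$TC(Y)\otimes Z\to TC(Y\otimes Z^{\mathrm{triv}})$$
is a $p$-adic equivalence. In particular, $L\,TC(Y)\to L\,TC(Y\otimes J)$ is an equivalence.

**2.3 Definition:** Let $Y$ be a connective cyclotomic $J$-module. Then $Y^{tC_p}$ is a $j^{tC_p}$-module, so it is $T(h)$-acyclic by 1.3. The same is then true of its homotopy orbits. Therefore both maps in
$$c:\ Y^{t\mathbb T}\xrightarrow{\ \gamma\ }(Y^{tC_p})^{h\mathbb T}\xrightarrow{\ \mathrm{can}\ }(Y^{tC_p})^{t\mathbb T}$$
are $T(h)$-equivalences. We define
$$P(Y)=L(Y^{t\mathbb T}),\qquad \Phi=(Lc)^{-1}\circ L(\varphi^{t\mathbb T}):P(Y)\to P(Y).$$
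We let $F(Y)=P(Y)^{\Phi=1}$ be the equalizer of $\Phi$ and the identity. Then $P$, $\Phi$ and $F$ are lax symmetric monoidal.

**2.4 Proposition:** For connective cyclotomic $J$-modules $Y$ there is a natural, lax symmetric monoidal pullback square
$$\begin{array}{ccc}
L\,TC(Y)&\longrightarrow&(LY)^{h\mathbb T}\\
\downarrow&&\downarrow\\
F(Y)&\longrightarrow&L\big((LY)^{t\mathbb T}\big).
\end{array}$$
Its vertical fibers are $L\Sigma Y_{h\mathbb T}$. In particular, $L\,TC(Y)\simeq F(Y)$ if $Y$ is $T(h)$-acyclic.

**Proof:** By definition, $F(Y)$ is the localized equalizer of
$$\varphi^{t\mathbb T},\ c:\ Y^{t\mathbb T}\rightrightarrows(Y^{tC_p})^{t\mathbb T}.$$
The transformation $\mathrm{can}$ maps the parallel pair of 2.1 to this one. For the first arrows this is the naturality of $\mathrm{can}$, and for the second arrows it is the definition of $c$. We obtain a diagram
$$\begin{array}{ccccc}
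L\,TC(Y)&\longrightarrow&L(Y^{h\mathbb T})&\longrightarrow&(LY)^{h\mathbb T}\\
\downarrow&&\downarrow&&\downarrow\\
F(Y)&\longrightarrow&L(Y^{t\mathbb T})&\longrightarrow&L\big((LY)^{t\mathbb T}\big).
\end{array}$$
On the targets of the parallel pairs, $\mathrm{can}$ is a $T(h)$-equivalence by 2.3. So the left square is a pullback. The right square is a pullback because its map of vertical fibers is the equivalence $L\Sigma Y_{h\mathbb T}\to L\Sigma(LY)_{h\mathbb T}$. $\Box$

It remains to identify $F$. This is done by the following result, which we prove in Section 5.

**2.5 Theorem:** Let $X$ be a connective cyclotomic spectrum. Suppose that

$(\ast)$ every map $A'\to A$ of admissible ring spectra induces an equivalence
$$L\,TC(X\otimes THH(A'))\to L\,TC(X\otimes THH(A)).$$

Then for every admissible $A$ both maps
$$F(X\otimes J)\longrightarrow F(X\otimes J\otimes THH(A))\longleftarrow L\,TC(X\otimes THH(A))$$
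are equivalences.

## 3 $K$-theory and $THH$ at height $h$

**3.1 Definition:** A stable category $\mathcal D$ is *connective* if it is generated, as a thick subcategory, by a set of objects between which all mapping spectra are connective.

Connective categories form a full symmetric monoidal subcategory of the stable categories. Each is a filtered union of categories $\mathrm{Perf}(R)$ with $R$ connective, so its $THH$ is connective.

**3.2 Lemma:** Let $\mathcal D$ be connective and $A$ admissible.

1. The map $A\to\lambda A=\lambda\mathbb S$ induces an equivalence $LK(\mathcal D\otimes A)\to LK(\lambda\mathcal D)$.
2. The following square is a pullback:
$$\begin{array}{ccc}
LK(\mathcal D)&\longrightarrow&L\,TC(\mathcal D)\\
\downarrow&&\downarrow\\
LK(\mathcal D\otimes A)&\longrightarrow&L\,TC(\mathcal D\otimes A).
\end{array}$$
3. $X=THH(\mathcal D)$ satisfies $(\ast)$.

**Proof:** By 2.2 and 3.1 we may assume in (1) and (2) that $\mathcal D=\mathrm{Perf}(R)$ with $R$ connective. The map $R\otimes A\to\lambda R$ is a $T(h-1)$-equivalence between $T(h)$-acyclic spectra, so (1) follows from purity. The map $R\to R\otimes A$ is an isomorphism on $\pi_0$, so (2) is the Dundas–Goodwillie–McCarthy theorem.

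By (1), a map $A'\to A$ induces an equivalence on the lower left corners of the squares in (2). It is the identity on the top rows. Hence it induces an equivalence on the lower right corners, which is (3). $\Box$

**3.3 Proof of Theorem B:** First let $\mathcal D$ be connective and put $X=THH(\mathcal D)$. Apply 2.4 to $Y=X\otimes J$. We have $LY\simeq LX$ by 1.2, and $L\,TC(Y)\simeq L\,TC(\mathcal D)$ by 2.2. By 3.2(3) and Theorem 2.5,
$$F(Y)\simeq L\,TC(\mathcal D\otimes A_0).$$
The transformation $L\,TC\to F$ is natural. So under these identifications the left map of 2.4 is the one induced by $\mathbb S\to A_0$.

We paste this square with the square 3.2(2), and use 3.2(1) to rewrite the lower left corner. This gives the required pullback for $\mathcal D$. Every map that we used or inverted is lax symmetric monoidal in $\mathcal D$.

Now let $\mathcal C$ be arbitrary. Let $\mathcal C^c$ be the stable category freely generated by the underlying additive category of $\mathcal C$. It is generated by the objects of $\mathcal C$, with mapping spectra $\tau_{\geq0}\mathrm{map}_{\mathcal C}(x,y)$, so it is connective. The free functor from additive to stable categories is symmetric monoidal. Hence $\mathcal C\mapsto\mathcal C^c$ and the counit $\mathcal C^c\to\mathcal C$ are lax symmetric monoidal.

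The counit is a filtered colimit of functors $\mathrm{Perf}(\tau_{\geq0}R)\to\mathrm{Perf}(R)$. It therefore induces an equivalence on $L\,THH$. Consider the square
$$\begin{array}{ccc}
LK(\mathcal C^c)&\longrightarrow&LK(\mathcal C)\\
\downarrow&&\downarrow\\
LK(\lambda\mathcal C^c)&\longrightarrow&LK(\lambda\mathcal C).
\end{array}$$
If $h\geq2$, the map $\tau_{\geq0}R\to R$ is a $T(h-1)\oplus T(h)$-equivalence. So both horizontal maps are equivalences by purity, and the pullback for $\mathcal C^c$ is the required pullback for $\mathcal C$.

Let $h=1$. The functor $\mathcal C^c\otimes\mathcal M_1\to\mathcal C\otimes\mathcal M_1$ takes generators to generators. It is fully faithful on them, because smashing with the endomorphism spectrum of $T(1)$ annihilates bounded above spectra. So it is an equivalence, and by 1.5 the square above is a pushout.

The map $\mathrm{can}\circ\mathrm{tr}$ on $LK(\mathcal C)$ and the map already constructed on $LK(\lambda\mathcal C^c)$ are naturally compatible on $LK(\mathcal C^c)$. They define the bottom map for $\mathcal C$. The resulting square is a pullback by the pasting law.

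Finally, an $E_n$-ring spectrum is an $E_{n-1}$-algebra in ring spectra [BFV], and lax symmetric monoidal constructions preserve $E_{n-1}$-algebras. $\Box$

**3.4 Proof of Theorem A:** Theorem B gives a natural fiber sequence
$$L\Sigma\,THH(R)_{h\mathbb T}\to LK(R)\to LK(\lambda R).$$
The map $\lambda f$ is a $T(h-1)$-equivalence between $T(h)$-acyclic ring spectra. By purity it induces an equivalence on the third terms. So the fibers of the maps induced by $f$ on the first two terms agree. $\Box$

Combining Theorem B with 1.5, we obtain

**3.5 Corollary:** For every stable category $\mathcal C$ there is a natural equivalence
$$LK(\mathcal C\otimes\mathcal M_h)\simeq L\Sigma\,THH(\mathcal C)_{h\mathbb T}.\qquad\Box$$

**3.6 Examples:** Let $Z$ be a connected based space with free loop space $\Lambda Z$, and let $\mathcal C=\mathrm{Perf}(\mathbb S[\Omega Z])$. Then $THH(\mathcal C)=\Sigma^\infty_+\Lambda Z$. So the $h$-th layer of the chromatic tower of Waldhausen's $A(Z)$ is $T(h)$-locally
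$$\Sigma\,\Sigma^\infty_+(E\mathbb T\times_{\mathbb T}\Lambda Z).$$

Next let $\mathcal C=\mathrm{Perf}(E)$. The augmentation $THH(E)\to E$ is a $K(h)$-equivalence [Ro1]. As a map of $E$-modules it is then a $T(h)$-equivalence. So the $K$-theory of perfect $\mathfrak m$-power torsion $E$-modules is $T(h)$-locally $\Sigma E\otimes\mathbb{CP}^\infty_+$.

The multiplicative structure makes the trace itself an equivalence in some cases.

**3.7 Corollary:** Let $R$ be a $T(h-1)$-acyclic $E_n$-ring spectrum with $n\geq2$. Then
$$\mathrm{tr}:LK(R)\longrightarrow\big(L\,THH(R)\big)^{h\mathbb T}$$
is an equivalence of $E_{n-1}$-ring spectra.

**Proof:** The connective cover $r=\tau_{\geq0}R$ is $T(h-1)$-acyclic too. By purity, $LK(\lambda r)$ and $LK(\lambda R)$ vanish. The bottom map of Theorem B for $r$ is a map of ring spectra with source $0$, so its target is $0$. This target is the same for $r$ and for $R$. Hence the bottom row of the square for $R$ vanishes. $\Box$

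This applies, for example, to Burklund's $E_n$-ring structures on generalized Moore spectra of type $h$ [Bu].

## 4 The $K$-theory of the telescopic spheres

In 4.1 and 4.2 we assume $h\geq2$.

**4.1 Proof of Theorem C(1):** We have a chain of equivalences of $E_\infty$-ring spectra
$$LK(L_{T(h-1)}\mathbb S)\xleftarrow{\ \simeq\ }LK(A_0)\xrightarrow{\ \simeq\ }L\,TC(A_0)\simeq F(J).$$
The first comes from purity. For the second, the fiber of the trace for $A_0$ agrees $p$-adically with the fiber of the trace for $\mathbb Z$. The latter is a $K(\mathbb Z)$-module, so it is $T(h)$-acyclic by Mitchell's theorem. The third is Theorem 2.5 for $X=THH(\mathbb S)=\mathbb S$, which satisfies $(\ast)$ by 3.2. By 1.3 we have $P(J)\simeq L\big((L\mathbb S)^{t\mathbb T}\big)$.

It remains to describe $\Phi$. Let $Z$ be a connective $j$-module, and let $p^\ast$ be the endomorphism of $Z^{h\mathbb T}=Z^{B\mathbb T}$ induced by $\mathbb T\to\mathbb T/C_p\cong\mathbb T$. The definition of the Frobenius of $Z^{\mathrm{triv}}$ gives $\varphi^{h\mathbb T}=\gamma\circ\mathrm{can}\circ p^\ast$. Therefore
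$$\varphi^{t\mathbb T}\circ\mathrm{can}=\mathrm{can}\circ\varphi^{h\mathbb T}=c\circ\mathrm{can}\circ p^\ast .$$
After localization this says $\Phi\circ\mathrm{can}=\mathrm{can}\circ p^\ast$. $\Box$

**4.2 Proof of Theorem C(2):** The connective cover $e=\tau_{\geq0}E$ is an $E_\infty$-$j$-algebra. We claim that both maps
$$L(F(J)\otimes e)\to F(J\otimes e^{\mathrm{triv}})\to F(e^{\mathrm{triv}})$$
are equivalences. By 2.4 it suffices to check this with $F$ replaced by $L\Sigma(-)_{h\mathbb T}$ and by $L\,TC$. In both cases it follows from 2.2 and the fact that $j\otimes e\to e$ is a $T(h)$-equivalence.

On $E$-modules, $L$ is $K(h)$-localization. So the completed $E$-homology of $K(L_{T(h-1)}\mathbb S)$ is $\pi_\ast F(e^{\mathrm{triv}})$.

Choose a coordinate $t\in E^0(B\mathbb T)$ with $[p](t)\equiv t^q$ modulo $\mathfrak m$. By 1.3 we have $P(e^{\mathrm{triv}})\simeq L(E^{t\mathbb T})$. Since $E_0((t))$ is flat over $E_0$, this spectrum is even periodic with
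$$\pi_0=\mathcal O:=E_0((t))^\wedge_{\mathfrak m}.$$
On $\mathcal O$, the map $\Phi$ is an $E_0$-algebra endomorphism, and so it is $\mathfrak m$-adically continuous. By 4.1 it restricts to $g(t)\mapsto g([p](t))$ on $E_0[[t]]$. This determines it on all of $\mathcal O$. The long exact sequence of the equalizer now gives the first assertion.

We compute the kernel and cokernel. The map $\Phi-1$ is zero on $E_0$. It is bijective on $tE_0[[t]]$, where $\Phi$ is topologically nilpotent for the $(\mathfrak m,t)$-adic topology.

The quotient $N=\mathcal O/E_0[[t]]$ is the completed free module on the $t^{-i}$ with $i>0$. Modulo $\mathfrak m$, the map $\Phi-1$ sends $t^{-i}$ to $t^{-qi}-t^{-i}$. These elements, together with the $t^{-i}$ for $q\nmid i$, form a basis of $N/\mathfrak m$. By completeness, $\Phi-1$ is injective on $N$, and its cokernel is the completed free module on the $t^{-i}$ with $q\nmid i$. The snake lemma finishes the proof. $\Box$

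We can now list all telescopic localizations of positive height of the layers of Waldhausen's tower.

**4.3 Corollary:** For $h,i\geq1$,
$$L_{T(i)}K(\mathcal M_h)\simeq
\begin{cases}
L_{T(h)}\Sigma\,\mathbb{CP}^\infty_+ & i=h,\\[2pt]
L_{T(h+1)}\big((L_{T(h+1)}\mathbb S)^{t\mathbb T}\big)^{\Phi=1} & i=h+1,\\[2pt]
0&\text{otherwise.}
\end{cases}$$

**Proof:** The case $i=h$ is 3.5. If $i\neq h,h+1$, the map $L^f_h\mathbb S\to L^f_{h-1}\mathbb S$ is a $T(i-1)\oplus T(i)$-equivalence, and purity applies.

For $i=h+1$, purity shows that $K(L^f_{h-1}\mathbb S)$ is $T(h+1)$-acyclic. It also shows that $K(L^f_h\mathbb S)\to K(L_{T(h)}\mathbb S)$ is a $T(h+1)$-equivalence. Now apply Theorem C at height $h+1$. $\Box$

## 5 Proof of Theorem 2.5

For an admissible ring spectrum $A$ we put
$$J_A=J\otimes THH(A),\qquad Y=X\otimes J,\qquad Y_A=X\otimes J_A .$$
We write $\iota$ for the maps induced by the unit of $A$, and $\rho$ for the maps induced by a map $A'\to A$.

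The spectrum $Y_A$ is an $A$-module, so it is $T(h)$-acyclic. By 2.2 and 2.4,
$$L\,TC(X\otimes THH(A))\to F(Y_A)$$
is an equivalence. This proves the assertion about the second map of Theorem 2.5. Together with $(\ast)$ it also gives

**5.1** For every map $A'\to A$ of admissible ring spectra, $\rho:F(Y_{A'})\to F(Y_A)$ is an equivalence.

Our strategy for the first map is to invert $\iota:P(Y)\to P(Y_A)$ up to the Frobenius. This needs a map of ring spectra out of $A$, and a homotopy between two such maps. Neither need exist for a given $A$. The next lemma provides both after changing $A$, and 5.1 shows that the change is harmless.

**5.2 Lemma:** Let $A$ be admissible and let $B$ be a $T(h)$-acyclic $E_\infty$-ring spectrum.

1. There is a map $A'\to A$ of admissible ring spectra such that $A'$ admits an $E_\infty$-map to $B$.
2. For any two $E_\infty$-maps $f,g:A\to B$ there is a map $A'\to A$ of admissible ring spectra along which $f$ and $g$ become homotopic as $E_\infty$-maps.

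**Proof:** Let $N$ be the fiber of $B\to\lambda B$. It is $\lambda$-acyclic. It is also $T(h)$-acyclic, because $B$ and $\lambda B$ are. Since $\mathbb S\to A$ is a $\lambda$-equivalence, the space of $E_\infty$-maps $A\to\lambda B$ is contractible.

For (1), let $D=A\times_{\lambda B}B$. It maps to $B$, and the fiber of $D\to A$ is $N$.

For (2), the composites of $f$ and $g$ with $B\to\lambda B$ are homotopic. So $f$ and $g$ define an $E_\infty$-map $A\to B\times_{\lambda B}B$. Let $D$ be its pullback along the diagonal of $B$. Then $f$ and $g$ become homotopic on $D$, and the fiber of $D\to A$ is $\Sigma^{-1}N$.

In both cases $D$ satisfies the hypotheses of 1.7, and we take $A'=D^\flat$. $\Box$

**5.3 Lemma:** Suppose that the admissible ring spectrum $A$ has an $E_\infty$-map to $j^{tC_p}$. Then there are a map $\Psi:P(Y_A)\to P(Y)$ and a map $A'\to A$ of admissible ring spectra such that
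$$\Psi\circ\iota\simeq\Phi:\ P(Y)\to P(Y),\qquad\quad \iota\circ\Psi\circ\rho\simeq\Phi\circ\rho:\ P(Y_{A'})\to P(Y_A).$$

**Proof:** Recall that $THH(A)$ is the free $E_\infty$-ring spectrum with $\mathbb T$-action on $A$ [MSV], [NS, IV.2.2]. So the given map extends to an equivariant $E_\infty$-map $THH(A)\to J^{tC_p}$. Since $J_A$ is the coproduct of $J$ and $THH(A)$, this map and the Frobenius $\varphi_J$ define an equivariant $E_\infty$-map
$$\psi_0:J_A\to J^{tC_p}\qquad\text{with}\qquad\psi_0\circ\iota\simeq\varphi_J .$$

Now consider the two equivariant $E_\infty$-maps
$$\iota^{tC_p}\circ\psi_0,\quad\varphi_{J_A}:\quad J_A\longrightarrow(J_A)^{tC_p}.$$
They agree on $J$, because $\iota$ is a cyclotomic map. Their target is a $j^{tC_p}$-algebra, so it is $T(h)$-acyclic by 1.3.

By 5.2(2) we can choose $A'\to A$ such that the two maps agree on $A'$. By the universal property of $THH$ they then agree equivariantly on $THH(A')$, and hence on the coproduct $J_{A'}$. Thus
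$$\iota^{tC_p}\circ\psi_0\circ\rho\simeq\varphi_{J_A}\circ\rho .$$

Define an equivariant map
$$\psi:\ Y_A=X\otimes J_A\xrightarrow{\ \varphi_X\otimes\psi_0\ }X^{tC_p}\otimes J^{tC_p}\xrightarrow{\ \mu\ }Y^{tC_p}.$$
By the naturality of $\mu$ and the description of the Frobenius of a product in 2.1, the two identities for $\psi_0$ give equivariant homotopies
$$\psi\circ\iota\simeq\varphi_Y,\qquad\iota^{tC_p}\circ\psi\circ\rho\simeq\varphi_{Y_A}\circ\rho .$$
Put $\Psi=(Lc)^{-1}\circ L(\psi^{t\mathbb T})$. The required identities follow by applying $L((-)^{t\mathbb T})$ and using the naturality of $c$. $\Box$

Let $Q_A$ be the cofiber of $\iota:P(Y)\to P(Y_A)$. It inherits an endomorphism $\Phi$, and the pair $(Q_A,\Phi)$ is functorial in $A$.

**5.4 Lemma:** For every admissible $A$ there is a map $A'\to A$ of admissible ring spectra such that
$$\Phi^2\circ\rho:\pi_\ast Q_{A'}\to\pi_\ast Q_A$$
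is zero.

**Proof:** The maps $\rho$ commute with $\Phi$, so it suffices to prove the statement for some admissible ring spectrum mapping to $A$. By 1.3 and 5.2(1) we may therefore assume that $A$ maps to $j^{tC_p}$. Choose $\Psi$ and $A'$ as in 5.3.

Let $z\in\pi_kQ_{A'}$. Its boundary $\partial z\in\pi_{k-1}P(Y)$ maps to zero in $\pi_{k-1}P(Y_{A'})$, and hence in $\pi_{k-1}P(Y_A)$. By the first identity of 5.3,
$$\partial\Phi z=\Phi\partial z=\Psi\iota\,\partial z=0 .$$
So $\Phi z$ is the image of some $w\in\pi_kP(Y_{A'})$. Then $\Phi^2\rho z$ is the image of $\Phi\rho w\in\pi_kP(Y_A)$. By the second identity, $\Phi\rho w=\iota\Psi\rho w$ comes from $\pi_kP(Y)$. Its image in $\pi_kQ_A$ is therefore zero. $\Box$

**5.5** Let $D_A$ be the fiber of $\Phi-1$ on $Q_A$. It is the cofiber of $F(Y)\to F(Y_A)$, so we have to show that $D_A\simeq0$. There is an exact sequence, natural in $A$,
$$0\to\mathrm{coker}(\Phi-1\mid\pi_{k+1}Q_A)\to\pi_kD_A\to\ker(\Phi-1\mid\pi_kQ_A)\to0 .$$
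On both outer terms $\Phi$ acts as the identity. Hence a map $A'\to A$ as in 5.4 induces zero on both outer terms.

Apply 5.4 a second time to obtain $A''\to A'$. The map $\pi_kD_{A''}\to\pi_kD_{A'}$ lands in the left-hand term of the sequence for $A'$. That term maps to zero in $\pi_kD_A$. So the composite
$$\pi_\ast D_{A''}\to\pi_\ast D_{A'}\to\pi_\ast D_A$$
is zero. By 5.1 it is also an isomorphism. Therefore $D_A\simeq0$.

This completes the proof of Theorem 2.5, and with it the proofs of Theorems A, B and C. $\Box$

## References

[AMMN] B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, On the Beilinson fiber square, Duke Math. J. 171 (2022).

[Be] A. Beilinson, Relative continuous $K$-theory and cyclic homology, Münster J. Math. 7 (2014).

[BFV] M. Brun, Z. Fiedorowicz, R.M. Vogt, On the multiplicative structure of topological Hochschild homology, Algebr. Geom. Topol. 7 (2007).

[BGT] A. Blumberg, D. Gepner, G. Tabuada, Uniqueness of the multiplicative cyclotomic trace, Adv. Math. 260 (2014).

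[BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, $K$-theoretic counterexamples to Ravenel's telescope conjecture, arXiv:2310.17459.

[BS] B. Bhatt, P. Scholze, Prisms and prismatic cohomology, Ann. of Math. 196 (2022).

[BSY] R. Burklund, T. Schlank, A. Yuan, The chromatic Nullstellensatz, arXiv:2207.09929.

[Bu] R. Burklund, Multiplicative structures on Moore spectra, arXiv:2203.14787.

[CMM] D. Clausen, A. Mathew, M. Morrow, $K$-theory and topological cyclic homology of henselian pairs, J. Amer. Math. Soc. 34 (2021).

[CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[DGM] B.I. Dundas, T. Goodwillie, R. McCarthy, The local structure of algebraic $K$-theory, Springer, London 2013.

[DR] S. Devalapurkar, A. Raksit, $THH(\mathbb Z)$ and the image of $J$, preprint (2025).

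[Go] T. Goodwillie, Relative algebraic $K$-theory and cyclic homology, Ann. of Math. 124 (1986).

[He] L. Herr, Sur la cohomologie galoisienne des corps $p$-adiques, Bull. Soc. Math. France 126 (1998).

[Ku] N. Kuhn, Tate cohomology and periodic localization of polynomial functors, Invent. Math. 157 (2004).

[Le] I. Levy, The algebraic $K$-theory of the $K(1)$-local sphere, arXiv:2209.05314.

[LMMT] M. Land, A. Mathew, L. Meier, G. Tamme, Purity in chromatically localized algebraic $K$-theory, J. Amer. Math. Soc. 37 (2024).

[Mi] S. Mitchell, The Morava $K$-theory of algebraic $K$-theory spectra, $K$-Theory 3 (1990).

[MSV] J.E. McClure, R. Schwänzl, R.M. Vogt, $THH(R)\cong R\otimes S^1$ for $E_\infty$ ring spectra, J. Pure Appl. Algebra 121 (1997).

[NS] T. Nikolaus, P. Scholze, On topological cyclic homology, Acta Math. 221 (2018).

[Ro1] J. Rognes, Galois extensions of structured ring spectra, Mem. Amer. Math. Soc. 192 (2008).

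[Ro2] J. Rognes, Chromatic redshift, arXiv:1403.4838.

[Wa] F. Waldhausen, Algebraic $K$-theory of spaces, localization, and the chromatic filtration of stable homotopy, Lecture Notes in Math. 1051, Springer, Berlin 1984.

[Yu] A. Yuan, Examples of chromatic redshift in algebraic $K$-theory, arXiv:2111.10837.

[Zh] J. Zha, Chromatic heights of homotopy fixed points of iterated topological Hochschild homology of connective spectra, arXiv:2611.23819.
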